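\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\vect}{\operatorname{vec}}

\title{Best Separable State in Time $\exp(d^{\varepsilon})$ from Tensor Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
One tensor network can be flattened into many different matrices, and each flattening reveals different spectral information. This freedom has been used to design algorithms for random tensors. It also appears in our analysis of a worst-case problem, \emph{best separable state}: given a measurement on $\C^d\otimes\C^d$, decide whether some product state is accepted with probability at least $c$, or every product state is accepted with probability at most $s$.

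For constants $s<c$, the best running time in the literature is $\exp(\tilde O(\sqrt d))$, however small $s$ is. We show that a spectral method solves the problem in time $\exp(\tilde O(d^{2/\KL(c\|s)}))$, where $\KL$ is the binary relative entropy. Thus for every $c,\varepsilon>0$ there is a constant $s>0$ for which time $\exp(d^\varepsilon)$ suffices. The same method handles $s=d^{-\varepsilon}$ in polynomial time. Both results come from a new quantum de Finetti theorem, which loses a factor $d^{O(1/\log k)}$ with $k$ copies. This rate is optimal.
\end{abstract}

\section{Introduction}

Spectral methods have had great success on tensor problems with random inputs, such as overcomplete tensor decomposition \cite{HSSS16} and orbit recovery \cite{MW19}. Moitra and Wein \cite{MW19} gave a common description of these methods: wire copies of the input into a tensor network, flatten the network along a well-chosen cut, and contract with a random tensor to break symmetry. Much less is known about what such methods can do on arbitrary inputs.

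A basic test case is the \emph{best separable state} (BSS) problem. We are given a matrix $0\preceq M\preceq I$ on $\C^d\otimes\C^d$ and want to estimate
$$h(M)=\max_{\|x\|=\|y\|=1}(x\otimes y)^*M(x\otimes y).$$
In the version $\mathrm{BSS}_{c,s}$ we must distinguish $h(M)\ge c$ from $h(M)\le s$. If $M$ is a projection and $c=1$, the question is whether a linear space of matrices contains a rank-one matrix or is far from all of them. In general, $h(M)$ is the best acceptance probability that two unentangled provers can achieve. The problem is closely tied to entanglement detection, injective tensor norms and the $2\to4$ norm \cite{HM13,BBH12}.

Brute force takes time $\exp(O(d))$. Barak, Kothari and Steurer \cite{BKS17} improved this to $\exp(\tilde O(\sqrt d))$ for $c=1$ and any constant $s<1$, and left open whether faster algorithms exist. The known lower bound is only quasi-polynomial \cite{HM13}. A natural benchmark is the theorem of Arora, Barak and Steurer \cite{ABS15} on unique games and small-set expansion: for each $\varepsilon>0$, a wide enough constant gap can be decided in time $\exp(n^\varepsilon)$. \emph{Does best separable state have such an algorithm, or does the exponent $1/2$ persist at every constant gap?}

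Existing techniques run into two obstacles. (i) Rounding a relaxation by measuring or reweighting requires a number of copies that is a fixed power of $d$, and asking only for a small constant value is not known to lower this power. (ii) Entropy arguments need only $\log d$ copies, but they control only measurements that can be performed with one-way classical communication \cite{BCY11}. A general $M$ can detect correlations that all such measurements miss.

In this paper we show that the algorithm exists. For every $M$, one eigenvalue of a matrix on $k=O(d^{2/\KL(c\|s)})$ copies decides $\mathrm{BSS}_{c,s}$. For $c=1$ the exponent is $2/\log_2(1/s)$, which is below $1/2$ as soon as $s<1/16$ and tends to zero with $s$. To our knowledge this is the first improvement of the exponent $1/2$ for general measurements at any constant gap. Perfect completeness is not needed. The result is about the decision problem: it does not produce a good product state, and it gives no speedup for narrow gaps.

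The matrix we use is a standard one, and our contribution is its analysis. We do not round its top eigenvector. Instead we use the eigenvector to build an input for a different tensor network, in which copies of $M$ are wired crosswise between two blocks of systems. At the right block size the two blocks are nearly independent, so this input does well. Unlike the eigenvector, it can be replicated as often as we like. We then flatten the replicated network along many cuts to make the input symmetric, and break the symmetry by a random contraction. The replicated network appears only in the proof, so its size costs nothing.

\section{Best separable state}

\subsection{Problem statement}

A \emph{state} is a positive semidefinite matrix of trace one. A state on $A\otimes B$ is \emph{separable} if it is a convex combination of states $xx^*\otimes yy^*$. For any $Q\succeq0$ on $A\otimes B$ we write
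$$h(Q)=\max_{\|x\|=\|y\|=1}(x\otimes y)^*Q(x\otimes y)=\max_{\sigma\text{ separable}}\Tr(Q\sigma).$$
In a tensor product of such matrices, all the first systems form one party and all the second systems form the other.

An instance of $\mathrm{BSS}_{c,s}$ is a matrix $0\preceq M\preceq I$ on $A\otimes B$, where $A=B=\C^d$ and $d\ge2$. It is promised that $h(M)\ge c$ or $h(M)\le s$, and the goal is to decide which. Running times suppress polynomial factors in the bit length of $M$.

\subsection{Symmetric extensions}

\begin{definition}
A state on $A\otimes B$ is \emph{$k$-exchangeable} if it is the $A_1B_1$ marginal of a state on $A_1\cdots A_kB_1\cdots B_k$ that is invariant under permuting the $A_i$ and, separately, under permuting the $B_i$.
\end{definition}

Separable states are $k$-exchangeable for every $k$. Quantum de Finetti theorems give approximate converses, and these underlie the usual hierarchies of relaxations for $h(M)$ \cite{DPS04}. The classical bounds on the distance to a separable state have the form $\mathrm{poly}(d)/k$ \cite{CKMR07,NOP09}. Some polynomial dependence on $d$ is necessary for a small distance, because the antisymmetric state is $\lfloor d/2\rfloor$-exchangeable and has trace distance at least $1/2$ from every separable state. We will be interested in the other regime, where $k$ is much smaller and we only want the distance to stay away from $1$.

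\subsection{Efficient algorithms}

\subsubsection{Restricted measurements}

If $M$ can be implemented by local measurements and one-way classical communication, then $h(M)$ can be estimated to constant additive error in quasi-polynomial time \cite{BCY11,BH17}. If $M$ has bounded Frobenius norm, polynomial time suffices \cite{Mal26,BM26}. Neither assumption holds for the projection onto a general subspace. For the instances coming from the $2\to4$ norm, Hopkins and Tiegel \cite{HT26} approximate the norm within a factor $d^{1/8}$ in polynomial time.

\subsubsection{General measurements}

The closest earlier result is the $\exp(\tilde O(\sqrt d))$ algorithm of \cite{BKS17}, which rounds a sum-of-squares relaxation by reweighting. Rounding in this subexponential regime was recently revisited in \cite{JWX26,AHR26}. In the other direction, constant-gap BSS requires time $d^{\tilde\Omega(\log d)}$ under the exponential time hypothesis \cite{HM13}.

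\section{Results and techniques}

\subsection{Notation}

We write $\log$ for the logarithm in base 2, and
$$\KL(c\|s)=c\log\frac cs+(1-c)\log\frac{1-c}{1-s}.$$
The entropy of a state is $S(\rho)=-\Tr(\rho\log\rho)$, and $\rho_X$ is its marginal on a system $X$. A bar denotes entrywise complex conjugation. We write $\vect(W)$ for the entries of a matrix $W$ listed as a vector, row by row, so that $(R\otimes\bar R)\vect(W)=\vect(RWR^*)$.

\subsection{Main result}

Let $\Pi$ be the orthogonal projection of $A^{\otimes k}\otimes B^{\otimes k}$ onto $\mathrm{Sym}^k(A)\otimes\mathrm{Sym}^k(B)$. Our algorithm computes
\begin{equation}\label{eq:lambda}
\lambda_k(M)=\lambda_{\max}\big(\Pi\,(M_{A_1B_1}\otimes I)\,\Pi\big).
\end{equation}
In graphical terms, this matrix is the average of all tensor networks obtained from one copy of $M$ and $2k-2$ bare wires by permuting legs of the same kind.

\begin{theorem}[subexponential algorithm for BSS]\label{thm:main}
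For any constants $0<s<c\le1$, there is a deterministic algorithm that solves $\mathrm{BSS}_{c,s}$ in time
$$\exp\Big(O\big(d^{\,2/\KL(c\|s)}\log d\big)\Big).$$
For any constants $c,\varepsilon\in(0,1]$, there is a deterministic polynomial-time algorithm that solves $\mathrm{BSS}_{c,\,d^{-\varepsilon}}$ for all sufficiently large $d$.
\end{theorem}

The analysis also yields a de Finetti theorem that is nontrivial when $k$ is an arbitrarily small power of $d$.

\begin{corollary}[de Finetti theorem with few copies]\label{cor:definetti}
Let $k\ge2$. For every $k$-exchangeable state $\rho$ on $\C^d\otimes\C^d$ there is a separable state $\sigma$ with
$$\tfrac12\|\rho-\sigma\|_1\le\sqrt{1-d^{-2/\lfloor\log k\rfloor}}.$$
\end{corollary}

The dependence on $k$ cannot be improved, apart from the constant 2.

\begin{proposition}[optimality of the rate]\label{prop:tight}
Let $k,t\ge1$ be integers and $d=(2k)^{2t}$. There is a projection $M$ on $\C^d\otimes\C^d$ with $\lambda_k(M)=1$ and
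$$h(M)\le(3/4)^t\le d^{-1/(5\log2k)}.$$
\end{proposition}

So for small constant $s$, the spectral method (\ref{eq:lambda}) needs $k=d^{\Theta(1/\log(1/s))}$ to solve $\mathrm{BSS}_{1,s}$ in the worst case. Corollary~\ref{cor:definetti} and Proposition~\ref{prop:tight} are proved in Appendix~\ref{app:omitted}. Appendix~\ref{app:onesided} treats states that extend on one side only.

Our proof that a good product state exists uses compactness. We leave open whether such a state can be found within the same running time.

\subsection{Summary of techniques}

Suppose that a $k$-exchangeable state passes the test $M$ with certainty, and let $\rho$ be its extension. The entropy per pair of the first $m$ pairs $A_iB_i$ lies between $0$ and $2\log d$. We can double $m$ about $\log k$ times, so some doubling lowers it by at most $\eta\approx2\log d/\log k$. At this scale, two blocks $X$ and $Y$ of $m$ pairs each have mutual information at most $2m\eta$.

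Now treat $X$ and $Y$ as the two parties. Every $A_i$ passes the test together with every $B_j$, so we can run $2m$ disjoint tests between $X$ and $Y$, as in Figure~\ref{fig:net}(a). Making the blocks independent costs only a factor $2^{-\eta}$ per test. We obtain a product state that does well on many tests at once. However, each party may be entangled across the tests, so this is not yet a solution to a single test.

To remove this entanglement, we add a conjugate copy of each test and replicate the whole network until it has $N\gg d^4$ conjugate pairs. A cut of the network is a \emph{mirror} if its two sides are conjugate to each other. If we flatten an optimal input along a mirror and replace the resulting matrices by their absolute values, the input remains optimal. The obvious mirror separates the tests from their conjugates. There are also mirrors that keep two conjugate pairs intact and put them on opposite sides, as in Figure~\ref{fig:net}(b). An input that is positive semidefinite along all of these is symmetric in the $N$ pairs. Contracting it with a random vector then costs only a factor polynomial in $N$, which disappears on taking $N$th roots.

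\begin{figure}[!ht]\centering
\begin{tikzpicture}
\node at (-1,2.9) {\bf (a)};
\draw (-0.5,-0.3) rectangle (0.5,2.4);
\draw (3.5,-0.3) rectangle (4.5,2.4);
\node at (0,2.7) {$X$};
\node at (4,2.7) {$Y$};
\foreach \y/\l/\r in {2.1/A_1/B_3,1.4/B_1/A_3,0.7/A_2/B_4,0/B_2/A_4}{
 \node at (0,\y) {$\l$};
 \node at (4,\y) {$\r$};
 \node at (2,\y) {$T$};
 \draw (0.5,\y)--(1.75,\y);
 \draw (2.25,\y)--(3.5,\y);
}
\begin{scope}[shift={(7.5,0)}]
\node at (-1,2.9) {\bf (b)};
\draw[dashed] (1.5,-0.3)--(1.5,2.6);
\foreach \y/\l/\r in {2.1/T_1/{\bar T_2},1.4/{\bar T_1}/T_2,0.7/T_3/{\bar T_3},0/T_4/{\bar T_4}}{
 \node at (0.5,\y) {$\l$};
 \node at (2.5,\y) {$\r$};
}
\end{scope}
\end{tikzpicture}
\caption{{\bf (a)} The crossed network for $m=2$. Each test is represented by a third-order tensor $T$, whose third leg is not drawn. {\bf (b)} A mirror for $N=4$ conjugate pairs. Composing it with the mirror $T_i\leftrightarrow\bar T_i$ exchanges pairs 1 and 2.}
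\label{fig:net}
\end{figure}

Our argument resembles \cite{MW19} in designing a larger network, flattening it along a non-obvious cut, and breaking symmetry by random contraction. Several ingredients are borrowed. Pigeonholing entropy increments is familiar from \cite{BCY11,BH17}. Pairing a test with its conjugate is due to Hayden and Winter \cite{HW08}. Replacing a vector by its matrix absolute value is the reflection positivity argument of Lieb \cite{Lie89}, and the polynomial loss on the symmetric subspace is the post-selection technique of \cite{CKR09}. We make no claim of novelty for the symmetrization and contraction steps on their own, and prove them in full for completeness. What is new is the crossed network at a well-chosen scale, which lets these tools act on a state with far fewer than $d$ copies, and the theorems that result.

\section{Proof for best separable state}

\subsection{Preliminaries}

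\subsubsection{Entropy}

We use two standard facts. The first is Golden's form of the Golden--Thompson inequality (\cite{Gol65}; see also \cite[Section~IX.3]{Bha97}): for Hermitian $H,K$,
\begin{equation}\label{eq:golden}
\Tr e^{H+K}\le\Tr\big[(e^{H/2}e^{K/2})^2\big].
\end{equation}
The second is the Gibbs variational principle: for Hermitian $H$ and any state $\rho$,
\begin{equation}\label{eq:gibbs}
\ln\Tr e^H\ge\Tr(\rho H)-\Tr(\rho\ln\rho).
\end{equation}

\begin{lemma}\label{lem:decouple}
Let $\rho$ be a state on $X\otimes Y$ with mutual information $I(X:Y)=S(\rho_X)+S(\rho_Y)-S(\rho)$, and let $R\succ0$ act on $X\otimes Y$. Then
$$\log h(R\otimes\bar R)\ge2\Tr(\rho\log R)-I(X:Y).$$
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be positive definite states on $X,Y$ and put $\omega=\alpha\otimes\beta$. The vectors $\vect(\alpha^{1/2})$ and $\vect(\beta^{1/2})$ have unit norm. Evaluating $R\otimes\bar R$ on their product and using (\ref{eq:golden}),
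$$h(R\otimes\bar R)\ge\Tr\big(\omega^{1/2}R\,\omega^{1/2}R\big)\ge\Tr e^{2\ln R+\ln\omega}.$$
By (\ref{eq:gibbs}),
$$\log h(R\otimes\bar R)\ge2\Tr(\rho\log R)+\Tr(\rho_X\log\alpha)+\Tr(\rho_Y\log\beta)+S(\rho).$$
Take $\alpha=(1-\delta)\rho_X+\delta I/\dim X$, choose $\beta$ likewise, and let $\delta\to0$.
\end{proof}

\subsubsection{Tensors and reflections}

We identify a complex third-order tensor $T$ with the form $T(x,y,z)=\sum T_{abc}x_ay_bz_c$. Its \emph{injective norm} $\|T\|$ is the maximum of $|T(x,y,z)|$ over unit vectors. The \emph{Kronecker product} $T\boxtimes T'$ is the network in which $T$ and $T'$ sit side by side, with corresponding legs bundled:
$$(T\boxtimes T')_{aa',bb',cc'}=T_{abc}T'_{a'b'c'}.$$
The norm of a Kronecker product does not depend on the order of the factors, and product inputs show that
\begin{equation}\label{eq:super}
\|T\boxtimes T'\|\ge\|T\|\,\|T'\|.
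\end{equation}

To a bipartite matrix $Q\succeq0$ we associate the tensor $T_Q(x,y,z)=z^\top Q^{1/2}(x\otimes y)$. Directly from the definitions,
\begin{equation}\label{eq:dictionary}
\|T_Q\|^2=h(Q),\qquad T_{Q\otimes Q'}=T_Q\boxtimes T_{Q'},\qquad T_{\bar Q}=\overline{T_Q}.
\end{equation}

An input to one leg of a Kronecker product of two tensors can be flattened to a matrix $W$. Write its singular value decomposition as $W=\sum_r s_ru_rv_r^*$ with all $s_r>0$, and define its two \emph{reflections}
$$W^{L}=\sum_rs_ru_ru_r^*=(WW^*)^{1/2},\qquad W^{R}=\sum_rs_rv_rv_r^*=(W^*W)^{1/2}.$$
Both have the same Frobenius norm as $W$.

\begin{lemma}\label{lem:reflect}
For third-order tensors $F,F'$ and matrices $W_1,W_2,W_3$ of matching sizes,
$$\big|(F\boxtimes\overline{F'})(W_1,W_2,W_3)\big|^2\le(F\boxtimes\overline F)(W_1^L,W_2^L,W_3^L)\cdot(F'\boxtimes\overline{F'})(W_1^R,W_2^R,W_3^R),$$
and both factors on the right are nonnegative. In particular, $\|F\boxtimes\overline{F'}\|^2\le\|F\boxtimes\overline F\|\,\|F'\boxtimes\overline{F'}\|$.
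\end{lemma}

\begin{proof}
Let $f,g$ be the column vectors listing the entries of $\overline F,\overline{F'}$, and let $W=W_1\otimes W_2\otimes W_3$. Reflection commutes with tensor products, so the claim reads $|f^*Wg|^2\le(f^*W^Lf)(g^*W^Rg)$. This is the Cauchy--Schwarz inequality for the sum $\sum_rs_r(f^*u_r)(v_r^*g)$.
\end{proof}

\begin{lemma}\label{lem:equality}
Let $G\succ0$ and let $W$ be a square matrix of the same size. Then
$$|\Tr(GW)|^2\le\Tr(GW^L)\Tr(GW^R).$$
If equality holds and $\Tr(GW)$ is a positive real number, then $W\succeq0$.
\end{lemma}

\begin{proof}
We have $\Tr(GW)=\sum_rs_rv_r^*Gu_r$. This is a positive definite inner product between the tuples $(v_r)$ and $(u_r)$, and the inequality is Cauchy--Schwarz. Equality forces $u_r=\zeta v_r$ for all $r$, with a single scalar $\zeta$. Then $W=\zeta W^R$, and $\Tr(GW)>0$ gives $\zeta>0$.
\end{proof}

\subsection{Main technical theorem}

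\begin{theorem}[main technical theorem]\label{thm:tech}
Let $k\ge2$, let $\rho_{AB}$ be a $k$-exchangeable state on $\C^d\otimes\C^d$, and let $0\preceq M\preceq I$. If $0<s<c\le1$ satisfy $h(M)\le s$ and $\Tr(M\rho_{AB})\ge c$, then
$$\KL(c\|s)\le\frac{2\log d}{\lfloor\log k\rfloor}.$$
\end{theorem}

Before proving this, we deduce the algorithm from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vectors $x^{\otimes k}\otimes y^{\otimes k}$ lie in the range of $\Pi$, so $\lambda_k(M)\ge h(M)$. If $\lambda_k(M)>0$, then a top eigenvector also lies in the range of $\Pi$. Its $A_1B_1$ marginal is a $k$-exchangeable state that is accepted with probability $\lambda_k(M)$.

For the first statement let $\kappa=\KL(c\|s)$, $\ell=\lceil(2\log d)/\kappa\rceil+1$ and $k=2^\ell\le4d^{2/\kappa}$. If $h(M)\ge c$ then $\lambda_k(M)\ge c$. If $h(M)\le s$ then either $\lambda_k(M)\le s$ or, by Theorem~\ref{thm:tech},
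$$\KL(\lambda_k(M)\|s)\le\frac{2\log d}{\ell}\le\kappa-\frac\kappa\ell.$$
The function $\KL(\cdot\|s)$ is increasing and H\"older continuous with exponent $1/2$ on $[s,1]$, so in either case $\lambda_k(M)\le c-\Omega(\ell^{-2})$. It therefore suffices to compute $\lambda_k(M)$ to within a small multiple of $\ell^{-2}$. The matrix has dimension $d^{2k}$ and $\Pi$ is an average of $(k!)^2$ permutation matrices, so this takes time $\exp(O(k\log d))$.

For the second statement fix an integer $\ell>4/(c\varepsilon)$ and let $k=2^\ell$, a constant. Let $d$ be large enough that $d^{-\varepsilon}<c/2$. If $h(M)\le d^{-\varepsilon}$ and $\lambda_k(M)\ge c/2$, then
$$\frac{c\varepsilon}2\log d-1\le\KL(c/2\,\|\,d^{-\varepsilon})\le\frac{2\log d}\ell,$$
which is false for large $d$. So it suffices to distinguish $\lambda_k(M)\ge c$ from $\lambda_k(M)<c/2$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:tech}. Let $\rho$ be the invariant extension of $\rho_{AB}$ to $A_1\cdots A_kB_1\cdots B_k$. Fix $t>0$, to be chosen at the end, and put
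$$\ell=\lfloor\log k\rfloor,\qquad\eta=\frac{2\log d}\ell,\qquad\gamma=(1+t)^{2c}\,2^{-\eta},$$
$$Q=I+tM,\qquad T=T_Q,\qquad U=T\boxtimes\bar T.$$
Our goal is to show that $\|U\|^2\ge\gamma$.

\subsection{Choosing the scale}

\begin{proposition}\label{prop:scale}
There is an integer $m$ with $1\le m\le k/2$ such that the blocks
$$X=A_1B_1\cdots A_mB_m,\qquad Y=A_{m+1}B_{m+1}\cdots A_{2m}B_{2m}$$
satisfy $I(X:Y)\le2m\eta$ in the state $\rho$.
\end{proposition}

\begin{proof}
Let $e(m)=\frac1mS(\rho_{A_1B_1\cdots A_mB_m})$, so that $0\le e(m)\le2\log d$. The sum of $e(2^j)-e(2^{j+1})$ over $j=0,\ldots,\ell-1$ telescopes and is at most $2\log d$. Hence some $m=2^j\le k/2$ has $e(m)-e(2m)\le\eta$. By invariance $S(\rho_X)=S(\rho_Y)=m\,e(m)$, and so $I(X:Y)=2m\,(e(m)-e(2m))$.
\end{proof}

\subsection{The crossed network}

\begin{proposition}\label{prop:cross}
With $m$ as in Proposition~\ref{prop:scale}, we have $\|U^{\boxtimes N}\|\ge\gamma^{N/2}$ for every positive multiple $N$ of $2m$.
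\end{proposition}

\begin{proof}
Consider the positive definite matrix
$$R=\bigotimes_{i=1}^m\big(Q_{A_iB_{m+i}}\otimes Q_{A_{m+i}B_i}\big)$$
on $X\otimes Y$. Its $2m$ factors act on disjoint pairs of systems, and by invariance each pair has marginal $\rho_{AB}$. Concavity gives $\log(1+tx)\ge x\log(1+t)$ for $x\in[0,1]$, so $\log Q\succeq\log(1+t)\,M$. Therefore
$$\Tr(\rho_{XY}\log R)=2m\Tr(\rho_{AB}\log Q)\ge2mc\log(1+t).$$
With $X$ and $Y$ as the two parties, Lemma~\ref{lem:decouple} and Proposition~\ref{prop:scale} now give $h(R\otimes\bar R)\ge\gamma^{2m}$.

The party $X$ holds the first system in half of the factors of $R$, and the second system in the other half. Let $U'$ be $U$ with its first two legs exchanged. By (\ref{eq:dictionary}),
$$\|U^{\boxtimes m}\boxtimes U'^{\boxtimes m}\|^2=h(R\otimes\bar R)\ge\gamma^{2m}.$$
Apply Lemma~\ref{lem:reflect} with $F=U^{\boxtimes m}$ and $\overline{F'}=U'^{\boxtimes m}$. Conjugating $U$ or $U'$ only reorders its two Kronecker factors, so
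$$\gamma^{2m}\le\|U^{\boxtimes2m}\|\,\|U'^{\boxtimes2m}\|=\|U^{\boxtimes2m}\|^2,$$
where the equality holds because exchanging two legs preserves the injective norm. This is the case $N=2m$, and (\ref{eq:super}) gives the other cases.
\end{proof}

\subsection{Symmetrizing by reflection}

Let $n_1=n_2=d$ and $n_3=d^2$ be the leg dimensions of $T$. An input to leg $p$ of $U^{\boxtimes N}$ is a vector $\psi_p\in(\C^{n_p}\otimes\C^{n_p})^{\otimes N}$. Call a triple of unit vectors \emph{optimal} if $|U^{\boxtimes N}(\psi_1,\psi_2,\psi_3)|=\|U^{\boxtimes N}\|$.

\begin{proposition}\label{prop:sym}
For every $N\ge2$ there is an optimal triple with $\psi_p\in\mathrm{Sym}^N(\C^{n_p}\otimes\C^{n_p})$ for $p=1,2,3$.
\end{proposition}

We first describe the flattenings used in the proof. The network $U^{\boxtimes N}$ has nodes $1,\ldots,N$ carrying $T$ and nodes $\bar1,\ldots,\bar N$ carrying $\bar T$. The entries $\psi_p(a)$ are indexed by labelings $a$ that give each node a value in $\{1,\ldots,n_p\}$.

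\begin{definition}
A \emph{mirror} $\mu$ arranges the $2N$ nodes in two lists $(v_1,\ldots,v_N\mid w_1,\ldots,w_N)$ so that, for each $i$, exactly one of $v_i,w_i$ is barred. We also write $\mu$ for the involution that exchanges each $v_i$ with $w_i$. The flattening $[\psi]_\mu$ is the matrix with entry $\psi(a)$ in row $(a_{v_1},\ldots,a_{v_N})$ and column $(a_{w_1},\ldots,a_{w_N})$.
\end{definition}

Along any mirror, $U^{\boxtimes N}$ takes the form $F\boxtimes\overline F$, where $F$ is the Kronecker product of the tensors in the first list. Let $\mathcal M$ consist of the mirrors
\begin{align*}
\mu_0&=(1,\ldots,N\mid\bar1,\ldots,\bar N),\\
\mu_{ij}&=(i,\ \bar i,\ l_1,\ldots,l_{N-2}\mid\bar j,\ j,\ \bar l_1,\ldots,\bar l_{N-2})\qquad(i<j),
\end{align*}
where $l_1,\ldots,l_{N-2}$ are the indices other than $i$ and $j$.

\begin{lemma}\label{lem:reference}
For each $p$ there is a vector $G_p\in(\C^{n_p}\otimes\C^{n_p})^{\otimes N}$ such that $[G_p]_\mu\succ0$ for every $\mu\in\mathcal M$.
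\end{lemma}

\begin{proof}
Choose a finite set $\mathcal Z$ of Hermitian matrices $Z\succeq I$ whose complex span is the space of all $n_p\times n_p$ matrices. Define
$$G_p(a)=\sum_{Z\in\mathcal Z}\ \prod_{l=1}^NZ(a_l,a_{\bar l}).$$
Then $[G_p]_{\mu_0}=\sum_ZZ^{\otimes N}\succ0$. Since $Z(a_j,a_{\bar j})=\overline{Z(a_{\bar j},a_j)}$, we also have
$$[G_p]_{\mu_{ij}}=\sum_Z\vect(Z)\vect(Z)^*\otimes Z^{\otimes(N-2)}\succeq\Big(\sum_Z\vect(Z)\vect(Z)^*\Big)\otimes I.$$
The right side is positive definite because $\mathcal Z$ spans.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sym}]
The optimal triples form a nonempty compact set. Among them, choose $\psi=(\psi_1,\psi_2,\psi_3)$ to maximize
$$\Phi(\psi)=\prod_{p=1}^3|\langle G_p,\psi_p\rangle|,$$
and multiply each $\psi_p$ by a phase so that $\langle G_p,\psi_p\rangle\ge0$. For every $\mu\in\mathcal M$ the matrix $[G_p]_\mu$ is Hermitian, so $\langle G_p,\psi_p\rangle=\Tr([G_p]_\mu[\psi_p]_\mu)$.

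Fix $\mu\in\mathcal M$. Let $\psi^L$ and $\psi^R$ be the triples of unit vectors whose $\mu$-flattenings are $[\psi_p]_\mu^L$ and $[\psi_p]_\mu^R$. By Lemma~\ref{lem:reflect}, the product of their values is at least $\|U^{\boxtimes N}\|^2>0$. Neither value can exceed $\|U^{\boxtimes N}\|$, so both triples are optimal. Their flattenings are nonzero and positive semidefinite, so $\Phi(\psi^L)$ and $\Phi(\psi^R)$ are positive. Hence $\Phi(\psi)>0$ as well. Lemma~\ref{lem:equality} and the choice of $\psi$ give
$$\Phi(\psi)^2\le\Phi(\psi^L)\,\Phi(\psi^R)\le\Phi(\psi)^2.$$
Thus equality holds in Lemma~\ref{lem:equality} for each $p$, and $[\psi_p]_\mu\succeq0$.

In particular $[\psi_p]_\mu$ is Hermitian for every $\mu\in\mathcal M$, which means that $\psi_p(a\circ\mu)=\overline{\psi_p(a)}$. Applying this for $\mu_0$ and for $\mu_{ij}$ shows that $\psi_p$ is invariant under their composition. This composition exchanges $i$ with $j$ and $\bar i$ with $\bar j$, and fixes all other nodes. Such exchanges generate all permutations of the $N$ pairs.
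\end{proof}

\subsection{Random contraction}

\begin{proposition}\label{prop:contract}
We have $h(Q\otimes\bar Q)=\|U\|^2\ge\gamma$.
\end{proposition}

\begin{proof}
The equality is (\ref{eq:dictionary}). Let $N$ be a positive multiple of $2m$ and take $\psi$ from Proposition~\ref{prop:sym}. Let $u_1,u_2,u_3$ be independent and uniform on the unit spheres of the spaces $\C^{n_p}\otimes\C^{n_p}$. The projection onto $\mathrm{Sym}^N(\C^{n_p}\otimes\C^{n_p})$ equals $D_p\,\E[(u_pu_p^*)^{\otimes N}]$, where
$$D_p=\binom{N+n_p^2-1}{N}\le(N+1)^{d^4}$$
(see e.g.\ \cite{Har13}). Therefore $\psi_p=D_p\,\E[\langle u_p^{\otimes N},\psi_p\rangle\,u_p^{\otimes N}]$. By Proposition~\ref{prop:cross} and trilinearity,
$$\gamma^{N/2}\le|U^{\boxtimes N}(\psi_1,\psi_2,\psi_3)|\le D_1D_2D_3\,\E|U(u_1,u_2,u_3)|^N\le(N+1)^{3d^4}\|U\|^N.$$
Take $N$th roots and let $N\to\infty$ with $d$ fixed.
\end{proof}

\subsection{Putting it all together}

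It remains to compare $h(Q\otimes\bar Q)$ with $h(M)$. Since $M\otimes\bar M\preceq M\otimes I$,
$$Q\otimes\bar Q\preceq I+(t+t^2)\,M\otimes I+t\,I\otimes\bar M.$$
A state that is a product between the two parties has a separable marginal on each of the two tests. Also $h(\bar M)=h(M)\le s$. It follows that $h(Q\otimes\bar Q)\le1+(2t+t^2)s$. Writing $w=(1+t)^2$, Proposition~\ref{prop:contract} becomes
$$c\log w-\log(1-s+ws)\le\eta,$$
and this holds for every $w>1$. If $c<1$, choose $w=\frac{c(1-s)}{s(1-c)}$. Then $1-s+ws=\frac{1-s}{1-c}$, and the left side equals $\KL(c\|s)$. If $c=1$, the left side tends to $\log(1/s)=\KL(1\|s)$ as $w\to\infty$. This proves Theorem~\ref{thm:tech}. \qed

\appendix

\section{Omitted proofs}\label{app:omitted}

\subsection{Proof of Corollary~\ref{cor:definetti}}

\begin{proof}
By the minimax theorem,
$$\min_{\sigma\text{ separable}}\tfrac12\|\rho-\sigma\|_1=\max_{0\preceq M\preceq I}\big(\Tr(M\rho)-h(M)\big).$$
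Fix $M$ and put $c=\Tr(M\rho)$ and $s=h(M)$. We may assume $c>s$. Then $M\ne0$, and so $s>0$. Let $b=\sqrt{cs}+\sqrt{(1-c)(1-s)}$. Jensen's inequality gives $b\ge2^{-\KL(c\|s)/2}$. Moreover
$$c-s=\big(\sqrt{c(1-s)}-\sqrt{s(1-c)}\big)\big(\sqrt{c(1-s)}+\sqrt{s(1-c)}\big),$$
where the first factor equals $\sqrt{1-b^2}$ and the second is at most 1. Hence $c-s\le\sqrt{1-2^{-\KL(c\|s)}}$, and Theorem~\ref{thm:tech} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tight}}

We use tensor powers of the antisymmetric state, a standard obstruction for de Finetti theorems \cite{CKMR07}, together with the following bound.

\begin{theorem}[\cite{CSW12}]\label{thm:csw}
For all $r\ge2$ and $n\ge1$, every unit vector in $(\wedge^2\C^r)^{\otimes n}\subseteq(\C^r)^{\otimes n}\otimes(\C^r)^{\otimes n}$ has a marginal $\alpha$ on the first party with $\Tr(\alpha^2)\le(3/4)^n$.
\end{theorem}

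\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Let $r=2k$, identify $\C^d$ with $(\C^r)^{\otimes2t}$, and let $M$ be the projection onto $(\wedge^2\C^r)^{\otimes2t}$. Then $h(M)$ is the largest eigenvalue attained by a marginal of a unit vector in this subspace. By Theorem~\ref{thm:csw}, $h(M)\le(3/4)^t$. The second bound follows from $t=\log d/(2\log2k)$ and $\log(4/3)>2/5$.

Let $\phi\in(\C^r)^{\otimes2k}$ be the totally antisymmetric unit vector. Regroup $\phi^{\otimes2t}$ as a vector on $2k$ systems of dimension $d$, and call them $A_1,\ldots,A_k,B_1,\ldots,B_k$. A transposition of two systems multiplies this vector by $(-1)^{2t}=1$, so it lies in the range of $\Pi$. It is also fixed by $M_{A_1B_1}$. Hence $\lambda_k(M)=1$.
\end{proof}

\section{Aside: one-sided extensions}\label{app:onesided}

The hierarchy of \cite{DPS04} extends only one of the two parties. Our bound carries over to this setting by a recovery argument in the style of Li and Winter \cite{LW18}.

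\begin{corollary}
Let $k\ge2$. Suppose that a state $\rho_{AB}$ on $\C^d\otimes\C^d$ extends to a state on $AB_1\cdots B_{k^2}$ that is invariant under permuting the $B_i$. Then there is a separable state $\sigma$ with
$$\tfrac12\|\rho_{AB}-\sigma\|_1\le\sqrt{1-d^{-2/\lfloor\log k\rfloor}}+\sqrt{\frac{2\log d}k}.$$
\end{corollary}

\begin{proof}
We use the theorem of Fawzi and Renner \cite{FR15}: for every state $\rho_{ABC}$ there is a channel $\mathcal R$ from $C$ to $AC$ with
$$\big\|\sqrt{\rho_{ABC}}\sqrt{\mathcal R(\rho_{BC})}\big\|_1\ge2^{-I(A:B|C)/2}.$$
By the Fuchs--van de Graaf inequality, the two states are then within trace distance $\sqrt{I(A:B|C)}$.

Since $I(A:B_1\cdots B_k)\le2\log d$, the chain rule gives $0\le j<k$ with $I(A:B_{j+1}|B_1\cdots B_j)\le(2\log d)/k$. Take $C=B_1\cdots B_j$, and let $\mathcal R'$ be $\mathcal R$ followed by discarding $C$. Apply $\mathcal R'$ to each of $k$ disjoint blocks of $j$ systems $B_i$, and keep $k$ further systems $B_i$. This uses at most $k^2$ systems. The resulting state is invariant under permuting the $k$ outputs and, separately, the $k$ kept systems. So its marginal on one output and one kept system is $k$-exchangeable. This marginal is within trace distance $\sqrt{(2\log d)/k}$ of $\rho_{AB}$. Now apply Corollary~\ref{cor:definetti}.
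\end{proof}

In particular, for fixed $\varepsilon>0$ and large $d$, a state that can be shared with $d^\varepsilon$ partners has trace distance at most $1-2^{-O(1/\varepsilon)}$ from a separable state.

\section{Design of the tensor network}

This section is informal and is not used in the proofs. It explains what goes wrong with simpler networks.

The simplest attempt is to replace $\rho_{AB}$ by the product of its marginals. This costs $I(A_1:B_1)$ bits, which can be $\log d$ for every $k$, for example when all systems hold the same random basis vector. A correlation of this kind is shared by all the systems, so a block of $m$ tests pays for it only once. Proposition~\ref{prop:scale} finds a block size at which the remaining cost per test is small.

The natural way to form blocks is to give $A_1\cdots A_m$ to one party and $B_1\cdots B_m$ to the other. The entropy argument controls a different cut, between two blocks of complete pairs. We could discard the $B$ systems of one block and the $A$ systems of the other, but then only $m$ tests would remain. Crossing the wires fits $2m$ tests into the same entropy budget and halves the exponent of the running time.

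The conjugate tests are needed for mirrors to exist. Giving them an independent input would double the entropy cost. In Lemma~\ref{lem:decouple}, the square roots of the marginals serve a test and its conjugate at once, which saves another factor of 2.

Finally, one might try to make the input symmetric by averaging it over permutations. This can shrink its norm by a factor $\sqrt{N!}$, or annihilate it. Since the random contraction needs $N$ to be larger than $d$, the loss per test would be polynomial in $d$. Reflection achieves the same symmetry with no loss.

\end{document}
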